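\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\IO}{I\Omega}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Platonic multiple flags}
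\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex reductive group. We consider the products of three flag varieties of $G$ whose heights form a Platonic triple, and prove that every $G$-orbit closure in them has a normalisation with rational singularities. The same holds in the stack of $G$-bundles on $\p^1$ equivariant under a finite subgroup of $\SL_2$. Both results come from a theorem on fixed loci in symplectic singularities, applied to Uhlenbeck spaces.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over $\C$. The $G$-orbit closures in a product of two flag varieties have the singularities of Schubert varieties, and these are rational \cite{Ram}. Much less is known for three factors, even when there are finitely many orbits. Achinger and Perrin \cite{AP} treated $G/P_1\times G/P_2\times G/B$ for $P_1$, $P_2$ cominuscule and $G$ simply laced: the orbit closures are then normal and Cohen--Macaulay, with rational resolutions. They also found a non normal closure for $\mathrm{Sp}_6$. Their method, like that of Brion \cite{Bri}, requires two of the factors to form a spherical variety, and the maps which raise an orbit to be birational. In this paper we prove a result for which neither is needed.

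For a parabolic subgroup $P\supseteq B$, let $\chi_P$ be the coweight equal to $0$ on the simple roots of the Levi subgroup of $P$ and to $1$ on the other simple roots. The \emph{height} of $P$ is
\[ h(P)=1+\max_\alpha\,\langle\chi_P,\alpha\rangle, \]
where $\alpha$ runs over the roots. Thus $h(P)=2$ means that $P$ is proper and cominuscule, and for $\GL_n$ the height is the number of blocks.

\begin{theo}\label{thm-flags}
Let $P_1,P_2,P_3$ be proper parabolic subgroups of $G$ such that
\[ \frac1{h(P_1)}+\frac1{h(P_2)}+\frac1{h(P_3)}>1. \]
Then $G$ has finitely many orbits in $G/P_1\times G/P_2\times G/P_3$, and every orbit closure $Y$ has the following properties.

\emph{(i)} The normalisation of $Y$ has rational singularities. In particular it is Cohen--Macaulay, and all its resolutions are rational.

\emph{(ii)} The local intersection cohomology of $Y$ at any point vanishes in odd degrees, and is of Hodge type $(k,k)$ in degree $2k$.
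\end{theo}

The heights allowed are $(2,2,r)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. The varieties of \cite{AP} belong to the first family, so one cannot omit the normalisation. The other three families contain varieties of types A, C, D and E in which no two factors form a spherical variety.

These triples classify the non cyclic finite subgroups of $\SL_2$, and Theorem \ref{thm-flags} is a consequence of the next statement. For $\Gamma\subset\SL_2$ finite, let $\Bun_G^\Gamma$ be the stack of $\Gamma$-equivariant $G$-bundles on $\p^1$. Properties of a closed substack are tested on smooth charts.

\begin{theo}\label{thm-bun}
Let $G$ be a reductive group, not necessarily connected, and let $\Gamma\subset\SL_2$ be finite. The closure of any point of $\Bun_G^\Gamma$ has properties \emph{(i)} and \emph{(ii)}.
\end{theo}

Theorem \ref{thm-bun} in turn rests on a result which has nothing to do with flags. By a symplectic variety we mean a variety with symplectic singularities in the sense of Beauville \cite{Bea}.

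\begin{theo}\label{thm-fixed}
Let $(X,\sigma)$ be an affine symplectic variety. Let $S$ be a reductive group, not necessarily connected, which acts on $X$ and multiplies $\sigma$ by a character. Assume that this character is trivial or has infinite order. Then every irreducible component of $X^S$ has properties \emph{(i)} and \emph{(ii)}. More generally, so has the closure of any connected component of the fixed locus of $S$ in a symplectic leaf.
\end{theo}

We never construct a resolution of an orbit closure. Instead we use a vanishing condition (K) on its intersection complex (Definition \ref{def-K}), which implies (i) and (ii). The two main steps are the following:
\begin{enumerate}
\item[(a)] condition (K) passes from an affine variety with a $\Gm$-action to the closures of the fixed components of its smooth locus (Proposition \ref{prop-loc});
\item[(b)] the transversal slices to point closures in $\Bun_G^\Gamma$ are, up to finite birational maps, closures of fixed components of $\Gamma\times\Gm$ in Uhlenbeck spaces of the plane (Proposition \ref{prop-slice}).
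\end{enumerate}
Symplectic varieties satisfy (K), so (a) leads to Theorem \ref{thm-fixed}. Normalised Uhlenbeck spaces are symplectic, so (b) then gives Theorem \ref{thm-bun}. Finally, the varieties of Theorem \ref{thm-flags} are smooth charts of $\Bun_G^\Gamma$.

For classical groups, the multiple flag varieties with finitely many orbits were classified in \cite{MWZ1,MWZ2,Mat}. The closest results on their singularities, besides \cite{AP}, are those of Bobi\'nski and Zwara \cite{BZ} for quivers of types A and D, and Brion's theorem on multiplicity-free subvarieties \cite{Bri}, recently refined in positive characteristic by Larson \cite{Lar}.

Condition (K) is modelled on Kaledin's vanishing theorem for symplectic resolutions \cite[\S2.4]{Ka1}. We claim no originality for the fact that symplectic varieties satisfy it. Such statements were obtained by Tighe \cite{Tig} for isolated singularities and by Xin \cite{Xin} when there is a symplectic resolution. The strategy used here appears for cones in Liang \cite[Appendix B]{Lia}; see also \cite{Dum}. We give a full proof because we need the statement without extra hypotheses. Step (a) is a singular version of the localisation argument of Carrell and Lieberman \cite{CL}. Step (b) has precedents in Kronheimer's description of nilpotent slices \cite{Kro}, in Braverman and Finkelberg's description of slices in the affine Grassmannian \cite{BF}, and in Hernandez and Leclerc's description of Dynkin quiver loci by graded quiver varieties \cite{HL}. The passage from flags to equivariant bundles is the usual one for parabolic bundles \cite{TW}.

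Section \ref{sec-K} introduces condition (K). Section \ref{sec-fixed} proves (a) and Theorem \ref{thm-fixed}, and Section \ref{sec-bun} proves (b). Theorems \ref{thm-flags} and \ref{thm-bun} are deduced in Section \ref{sec-proof}. Section \ref{sec-ex} gives examples and describes the limits of the results.

\tableofcontents

\section{A vanishing condition}\label{sec-K}

We use Saito's mixed Hodge modules \cite{Sa1,Sa2}; see \cite{KS} for an account of their graded de Rham complexes. Let $Y$ be an irreducible variety of dimension $n$. Let $\cI_Y$ be its intersection complex in $D^b\mathrm{MHM}(Y)$, shifted so as to be $\Q$ in degree $0$ on $Y_\reg$. Put
\[ \IO^p_Y=\Gr^F_{-p}\DR(\cI_Y)[p]\in D^b_{\mathrm{coh}}(Y). \]
This complex is $\Omega^p$ on $Y_\reg$, and it is zero unless $0\le p\le n$. For an equidimensional variety we take the direct sum over the components. We need four standard facts.

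\smallskip
(H1) Let $Y$ be closed of codimension $c$ in a smooth variety $V$, and let $(\mathcal M,F)$ be the filtered left $\mathcal D_V$-module of $\cI_Y[n]$. Then $\IO^p_Y$ is the $\oo_V$-linear complex
\[ \Omega_V^{c+p}\otimes\Gr^F_c\mathcal M\to\Omega_V^{c+p+1}\otimes\Gr^F_{c+1}\mathcal M\to\cdots, \]
which starts in degree $0$. In particular $\cH^q(\IO^p_Y)=0$ for $p+q>n$.

(H2) The Grothendieck dual of $\IO^p_Y$ is $\IO^{n-p}_Y[n]$. Hence, for a scheme point $\eta$ of codimension $e$, the local cohomology $H^j_\eta(\IO^p_Y)$ is Matlis dual to $\cH^{e-j}(\IO_Y^{n-p})_\eta$.

(H3) The functor $\Gr^F\DR$ commutes with projective direct images. If $\pi:\widetilde Y\to Y$ is a projective resolution, then $\cI_Y$ is a direct summand of $\pi_*\Q$. So $\IO^p_Y$ is a direct summand of $R\pi_*\Omega^p_{\widetilde Y}$.

(H4) For $y\in Y$, the filtered analytic de Rham complex gives a spectral sequence
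\[ E_1^{p,q}=\cH^q(\IO^p_Y)^{\mathrm{an}}_y\Longrightarrow \cH^{p+q}(\cI_Y)_y\otimes\C, \]
whose abutment is the local intersection cohomology at $y$.

\begin{defi}\label{def-K}
We say that $Y$ satisfies (K) at a point $y$ if $\cH^q(\IO^p_Y)_y=0$ for all $q>p$. It satisfies (K) if this holds at every point.
\end{defi}

\begin{lemm}\label{lem-formal}
\emph{(i)} If $f:Y'\to Y$ is finite and birational, then $Y'$ satisfies \emph{(K)} if and only if $Y$ does.

\emph{(ii)} If $f:Y'\to Y$ is smooth, then $Y'$ satisfies \emph{(K)} at $y'$ if and only if $Y$ does at $f(y')$.
\end{lemm}

\begin{proof}
(i) We have $f_*\cI_{Y'}=\cI_Y$, so $f_*\IO^p_{Y'}=\IO^p_Y$.

(ii) Locally $Y'$ is \'etale over $Y\times\A^r$, and $\IO^p_{Y\times\A^r}=\bigoplus_{a\ge0}\IO_Y^{p-a}\boxtimes\Omega^a_{\A^r}$.
\end{proof}

\begin{prop}\label{prop-K}
A variety satisfying \emph{(K)} has properties \emph{(i)} and \emph{(ii)} of Theorem \ref{thm-flags}.
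\end{prop}

\begin{proof}
We may assume $Y$ irreducible. Let $\pi$ be as in (H3). By Grauert--Riemenschneider vanishing, $R\pi_*\Omega^n_{\widetilde Y}$ is a torsion free sheaf of rank one. It is therefore equal to its summand $\IO^n_Y$. Duality gives $\IO^0_Y=R\pi_*\oo_{\widetilde Y}$, so (K) gives $R^q\pi_*\oo_{\widetilde Y}=0$ for $q>0$. Since $\pi$ factors through the normalisation, which is finite over $Y$, this proves (i).

Let $i:\{y\}\to Y$ be a point and let $H=H^k(i^*\cI_Y)$. By (K), the filtration of $H_\C$ defined by (H4) has its step of index $\lceil k/2\rceil$ equal to $H_\C$. The adjunction $\cI_Y\to i_*i^*\cI_Y$ induces a morphism of filtered de Rham complexes, so this filtration is contained in the Hodge filtration of $H$. Hence every Hodge type $(a,b)$ of $H$ has $a\ge k/2$, and by conjugation $b\ge k/2$. But $\cI_Y$ is pure of weight $0$, so $H$ has weights at most $k$. Thus $a=b=k/2$, which proves (ii).
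\end{proof}

\section{Fixed points in symplectic varieties}\label{sec-fixed}

\subsection{Vanishing on a symplectic variety}

A \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\sigma$ on $X_\reg$ which extends to a regular form on one, hence any, resolution. It carries a Poisson bracket. By \cite[Theorems 2.3 and 2.5]{Ka1}, it is a finite union of \emph{leaves}. These are smooth, connected, locally closed Poisson subvarieties on which the bracket is non degenerate, and the normalisation of the closure of a leaf is again a symplectic variety.

\begin{lemm}\label{lem-ext}
Let $Z\subset X_\reg$ be smooth, irreducible and locally closed. Then $\sigma|_Z$ extends to any resolution of $\overline Z$.
\end{lemm}

\begin{proof}
Take a resolution of $X$ which is an isomorphism over $X_\reg$, and pull the extension of $\sigma$ back to a resolution of the strict transform of $\overline Z$.
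\end{proof}

\begin{prop}\label{prop-symp}
A symplectic variety $X$ of dimension $n=2m$ satisfies \emph{(K)}. Moreover $\cH^q(\IO^p_X)=0$ for all $p$ if $q\ge\max(m,1)$.
\end{prop}

\begin{proof}
We use induction on $m$. We may assume that $m>0$ and that $X$ is affine. Let $\Sigma$ be the finite set of leaves of dimension zero, and let $U=X\setminus\Sigma$.

\smallskip
\emph{Step 1. If $x$ lies on a leaf of dimension $2d>0$, then $\cH^q(\IO^p_X)_x=0$ for $q>p$ and for $q\ge\max(m-d,1)$.}

Choose functions $f_1,\dots,f_{2d}$ vanishing at $x$ such that the matrix $(\{f_i,f_j\})$ is invertible at $x$. Embed $X$ in an affine space $V$ having the $f_i$ among its coordinates. Let $V'\subset V$ be their zero locus and let $X'=X\cap V'$. Lift the Hamiltonian vector fields of the $f_i$ to $V$. Their flows preserve $X$, and composing them gives an analytic isomorphism of pairs
\[ \Delta^{2d}\times(V',X')\simeq(V,X) \]
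near $x$, where $\Delta$ is a disc. So near $x$ the variety $X'$ is normal, and $X'_\reg=X'\cap X_\reg$. The form $\sigma$ is non degenerate on $X'_\reg$ wherever $(\{f_i,f_j\})$ is invertible. By Lemma \ref{lem-ext}, $X'$ is near $x$ a symplectic variety of dimension $2(m-d)$.

The product decomposition also shows that $V'$ is non characteristic for the module $\mathcal M$ of (H1), and that $\mathcal M$ restricts to the corresponding module $\mathcal M'$ for $X'$. Therefore $\Gr^F\mathcal M\otimes^L\oo_{V'}=\Gr^F\mathcal M'$ near $x$; see \cite[Theorem 9.3]{Sch}. Filter $\Omega^\bullet_V|_{V'}$ by the powers of the ideal generated by the $df_i$. This filters $\IO_X^p\otimes^L\oo_{V'}$ with graded pieces $\bigwedge^a\C^{2d}\otimes\IO^{p-a}_{X'}$ for $a\ge0$. By Nakayama's lemma, $-\otimes^L\oo_{V'}$ preserves the top non zero cohomological degree at $x$. The claim follows from the induction hypothesis.

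\smallskip
\emph{Step 2. For $p<m$ there is a morphism $L:\IO^p_X\to\IO_X^{n-p}$ which is an isomorphism on $U$.}

Let $\pi:\widetilde X\to X$ be a projective resolution which is an isomorphism over $X_\reg$. Using (H3), define $L$ as the composite
\[ \IO^p_X\to R\pi_*\Omega^p_{\widetilde X}\xrightarrow{\ \sigma^{m-p}\wedge\ }R\pi_*\Omega^{n-p}_{\widetilde X}\to\IO^{n-p}_X. \]
Its cone $C$ vanishes on $X_\reg$. Suppose that $\eta\in U$ is a generic point of the support of $C$, and let $e\ge2$ be its codimension. The leaf containing $\eta$ has dimension $2d\ge n-e$. By Step 1, all the complexes $(\IO^k_X)_\eta$ lie in degrees at most $e/2-1$, and hence so does $C_\eta$. By (H2), all the complexes $R\Gamma_\eta(\IO^k_X)$ lie in degrees at least $e/2+1$. So $C_\eta=R\Gamma_\eta(C)$ lies in degrees at least $e/2$. Thus $C_\eta=0$, a contradiction.

\smallskip
\emph{Step 3. We have $\cH^q(\IO^p_X)=0$ for $p<q<n-p$.}

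By (H1) and (H2), $H^q_\Sigma(X,\IO^p_X)=0$ because $q<n-p$. So the composite
\[ H^q(X,\IO^p_X)\to H^q(U,\IO^p_X)\xrightarrow{\ L\ }H^q(U,\IO^{n-p}_X) \]
is injective. It factors through $H^q(X,\IO_X^{n-p})$, which vanishes by (H1) because $q>p$ and $X$ is affine.

\smallskip
\emph{Step 4. We have $\cH^{n-p}(\IO^p_X)=0$ for $p\le m$.}

Consider the term $E_1^{p,n-p}$ of (H4) at any point. The differentials leaving it vanish by (H1). Those entering it come from positions $(p',n-1-p')$ with $p'<m$, and these terms vanish by Step 3. So $E_1^{p,n-p}$ is a subquotient of the local intersection cohomology in degree $n$, which is zero.

\smallskip
Steps 3 and 4 together with (H1) give (K). If $q\ge m$, then $q>p$, or $p+q>n$, or $p=q=m$. In each case $\cH^q(\IO^p_X)=0$.
\end{proof}

\subsection{Localisation}

The next result does not involve a symplectic form.

\begin{prop}\label{prop-loc}
Let $X$ be an irreducible affine variety with a $\Gm$-action, and let $Z$ be a connected component of $(X_\reg)^{\Gm}$. If $X$ satisfies \emph{(K)}, then so does $\overline Z$.
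\end{prop}

\begin{proof}
For $r>0$, let $X_r=(\A^{r+1}\setminus0)\times^{\Gm}X$. This is a Zariski locally trivial fibration over $\p^r$ with fibre $X$. We first show that
\begin{equation}\label{eq-Xr}
H^q(X_r,\IO^p_{X_r})=0\quad\text{for }p<q<r.
\end{equation}
Embed $X$ equivariantly in a representation $V$. Then $X_r$ is closed in the vector bundle $V_r\to\p^r$. On each standard chart of $\p^r$, the filtered $\mathcal D$-module of $X_r$ is the pull-back of that of $X$, and these pull-backs are glued by the $\Gm$-action. Filter the complex (H1) for $X_r\subset V_r$ by the number of differentials coming from $\p^r$. The direct image on $\p^r$ of the $a$-th graded piece is
\[ \bigoplus_{k\in\mathbb Z}\Omega^a_{\p^r}(k)\otimes\Gamma(X,\IO_X^{p-a})_k. \]
Here $\Gamma(X,\IO_X^{p-a})$ is the complex of global sections of (H1), and the index $k$ denotes a weight space. Hence the group in \eqref{eq-Xr} is built from subquotients of sums of the spaces
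\[ H^j(\p^r,\Omega^a(k))\otimes H^{q-j}(X,\IO_X^{p-a})_k. \]
Suppose that such a space is non zero. Then $j\le q<r$, so $j=0$ or $j=a$ by Bott's formula. Also $q-j\le p-a$ by (K). Thus $q\le p$, which proves \eqref{eq-Xr}.

Let $c$ be the codimension of $Z$, take $r\ge c$, and put $Y=\overline Z\times\p^r\subset X_r$. Choose a projective resolution $\widetilde X\to X_r$ which is an isomorphism over the smooth locus. Choose a projective resolution $\widetilde Y$ of the strict transform of $Y$ which is an isomorphism over $Z\times\p^r$. The map $f:\widetilde Y\to\widetilde X$ gives a Gysin morphism and a restriction morphism
\[ f_*\Q_{\widetilde Y}(-c)[-2c]\to\Q_{\widetilde X}\to f_*\Q_{\widetilde Y}. \]
Push them forward to $X_r$ and pass to the direct summands given by (H3). We obtain morphisms
\begin{equation}\label{eq-gysin}
\cI_Y(-c)[-2c]\to\cI_{X_r}\to\cI_Y
\end{equation}
in $D^b\mathrm{MHM}(X_r)$, which are the usual Gysin and restriction morphisms over the smooth locus of $X_r$. On $Z\times\p^r$ their composite is the product with the top Chern class of the normal bundle. The restriction of this class to $\{z\}\times\p^r$ is $\pm w_1\cdots w_c\,u^c$, where $u$ is the hyperplane class and the $w_i$ are the weights of $\Gm$ on the normal space to $Z$. All the $w_i$ are non zero.

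The direct image of $\cI_Y$ under $Y\to\overline Z$ is $\bigoplus_{a=0}^r\cI_{\overline Z}(-a)[-2a]$. Take the direct image of the composite \eqref{eq-gysin}, and then its component from the summand $a=0$ of the source to the summand $a=c$ of the target. This is an endomorphism of $\cI_{\overline Z}(-c)[-2c]$ which equals $\pm w_1\cdots w_c$ on $Z$. It is an isomorphism, since $\cI_{\overline Z}$ is a shifted simple object.

Now apply $\Gr^F\DR$ and take hypercohomology. We get an automorphism of $H^q(\overline Z,\IO^p_{\overline Z})$ which factors through $H^{q+c}(X_r,\IO^{p+c}_{X_r})$. For $q>p$ and $r>q+c$, the latter group vanishes by \eqref{eq-Xr}. Since $\overline Z$ is affine, it satisfies (K).
\end{proof}

\subsection{Proof of Theorem \ref{thm-fixed}}

We prove a more precise statement.

\begin{prop}\label{prop-fixed}
Let $X$ and $S$ be as in Theorem \ref{thm-fixed}, let $L$ be a leaf of $X$, and let $Z$ be a connected component of $L\cap X^S$. Then $\overline Z$ satisfies \emph{(K)}.
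\end{prop}

\begin{proof}
The group $S$ permutes the leaves, so it stabilises $L$. The normalisation of $\overline L$ satisfies the hypotheses made on $X$. By Lemma \ref{lem-formal}, we may therefore assume that $Z$ is a component of $(X_\reg)^S$.

Let $\varepsilon$ be the character by which $S$ acts on $\sigma$, and let $S_0$ be its kernel. This is a reductive group. Let $Z_0$ be the component of $(X_\reg)^{S_0}$ containing $Z$. It is smooth, and $\sigma|_{Z_0}$ is symplectic. We claim that the normalisation $X_0$ of $\overline{Z_0}$ is a symplectic variety.

By reductivity, every function on $\overline{Z_0}$ is the restriction of an $S_0$-invariant function on $X$. The Hamiltonian vector field of an invariant function is tangent to $Z_0$. Hence $\C[\overline{Z_0}]$ is stable under the Poisson bracket of $Z_0$, and this bracket extends to the normalisation by \cite{Ka2}. On the other hand, $\sigma|_{Z_0}$ extends to a resolution of $X_0$ by Lemma \ref{lem-ext}. So on $(X_0)_\reg$ we have a regular bivector and a regular closed $2$-form which are inverse to each other on a dense open set. The form is then non degenerate everywhere on $(X_0)_\reg$, which proves the claim.

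By Proposition \ref{prop-symp}, $X_0$ satisfies (K). If $\varepsilon$ is trivial, then $Z=Z_0$ and we are done. Otherwise $\varepsilon$ has infinite order, so it is non trivial on some central cocharacter of the identity component $S^\circ$. Summing the conjugates of this cocharacter under $S/S^\circ$, we get a central cocharacter $\lambda$ of $S$ on which $\varepsilon$ is non trivial. Then $S=S_0\cdot\lambda(\Gm)$. So $\Gm$ acts on $X_0$, and $Z$ is open and dense in a component of $((X_0)_\reg)^{\Gm}$. By Proposition \ref{prop-loc}, its closure in $X_0$ satisfies (K). This closure is finite and birational over $\overline Z$, and Lemma \ref{lem-formal} applies.
\end{proof}

An irreducible component of $X^S$ meets some leaf in a dense open subset, so it is one of the varieties $\overline Z$ above. Theorem \ref{thm-fixed} now follows from Proposition \ref{prop-K}.

\section{Structure of equivariant bundles}\label{sec-bun}

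Let $G$ be a reductive group, possibly disconnected, and let $\Gamma\subset\SL_2$ be finite. The stack $\Bun_G^\Gamma$ is smooth, and the first order deformations of a bundle $E$ are given by $H^1(\p^1,\ad E)^\Gamma$.

Put $S=\Gamma\times\Gm$. It acts linearly on $\A^2$, with $\Gm$ acting by scalars. We write $\p^2=\A^2\cup\ell$, with coordinates $[x:y:z]$ and $\ell=\{z=0\}$, and we denote the origin of $\A^2$ by $o$. A $\Gamma$-equivariant bundle on $\p^1$ is the same as an $S$-equivariant bundle on $\A^2\setminus o$.

\subsection{Points}

For a homomorphism $\rho:S\to G$, let $E_\rho$ be the trivial $G$-bundle with the action $s(v,g)=(sv,\rho(s)g)$. We use this notation over any $S$-scheme, and also for the corresponding point of $\Bun_G^\Gamma$.

\begin{lemm}\label{lem-triv}
Let $S$ act on $\Spec A$, where $A=\bigoplus_{k\ge0}A_k$ is the weight decomposition for $\Gm$ (with either sign convention). Let $E$ be an equivariant $G$-bundle on $\Spec A$. Any equivariant isomorphism $E\simeq E_\rho$ over $\Spec A_0$ extends to $\Spec A$.
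\end{lemm}

\begin{proof}
Let $S$ act on $E$ by $e\mapsto se\rho(s)^{-1}$. We must extend an equivariant section of the smooth affine morphism $E\to\Spec A$. It extends to the successive infinitesimal neighbourhoods of $\Spec A_0$, and this can be done equivariantly since $S$ is linearly reductive. In the limit we get an equivariant homomorphism $\C[E]\to\prod_kA_k$. Its image consists of $\Gm$-finite vectors, so it lies in $A$.
\end{proof}

\begin{lemm}\label{lem-points}
An $S$-equivariant $G$-bundle on $\A^2\setminus o$ extends uniquely to $\A^2$. It is isomorphic to $E_\rho$, where $\rho$ describes the action on the fibre at $o$. In particular $\Bun_G^\Gamma$ has countably many points.
\end{lemm}

\begin{proof}
Embed $G$ in some $\GL(W)$. The associated vector bundle extends to a reflexive sheaf on $\A^2$, which is locally free. The reduction to $G$ is a section of a bundle with affine fibre $\GL(W)/G$, so it extends over $o$. Isomorphisms extend for the same reason, and hence so does the action of $S$. Now apply Lemma \ref{lem-triv}. There are countably many conjugacy classes of homomorphisms $S\to G$.
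\end{proof}

\subsection{Slices}

Fix $\rho:S\to G$. Let $\g=\bigoplus\g_k$ be the grading defined by $\rho|_{\Gm}$. On $\p^1$ we have $\ad E_\rho=\bigoplus\g_k\otimes\oo(k)$. A \emph{framing} of an equivariant bundle on $\p^2\setminus o$ is an equivariant isomorphism with $E_\rho$ over $\ell$. Consider the finite dimensional nilpotent Lie algebra
\[ \n=\bigoplus_{k\ge1}\g_{-k}\otimes\big(x^{-1}y^{-1}\C[x^{-1},y^{-1}]\big)_{-k}, \]
where the second index is the degree. Let $N=\exp\n$. Its elements are $G$-valued functions on $U_x\cap U_y$, where $U_x=\{x\ne0\}$ and $U_y=\{y\ne0\}$ cover $\p^2\setminus o$, and where we write functions with $z=1$.

\begin{lemm}\label{lem-N}
Taking its elements as transition functions makes $N$ a fine moduli space of framed $\Gm$-equivariant $G$-bundles on $\p^2\setminus o$. These bundles have no non trivial automorphisms.
\end{lemm}

\begin{proof}
By Lemma \ref{lem-triv} for $\Gamma=1$, a family of such bundles over an affine base is isomorphic to $E_\rho$ over $U_x$ and over $U_y$, compatibly with the framing. The equivariant automorphisms of $E_\rho$ over $U_x$, $U_y$ and $U_x\cap U_y$ which are trivial on $\ell$ are the exponentials of the nilpotent Lie algebras
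\[ \n_x=\bigoplus_{k\ge1}\g_{-k}\otimes\C[x^{\pm1},y]_{-k},\qquad \n_y=\bigoplus_{k\ge1}\g_{-k}\otimes\C[x,y^{\pm1}]_{-k} \]
and $\n_{xy}=\bigoplus_{k\ge1}\g_{-k}\otimes\C[x^{\pm1},y^{\pm1}]_{-k}$. For a monomial $x^ay^b$ of negative degree, exactly one of the following holds: $a\ge0$, or $b\ge0$, or both exponents are negative. So $\n_{xy}=\n_y\oplus\n\oplus\n_x$, compatibly with the grading by $k$. By induction on $k$, multiplication
\[ \exp\n_y\times\exp\n\times\exp\n_x\to\exp\n_{xy} \]
is bijective, with coefficients in any $\C$-algebra. Both assertions follow.
\end{proof}

The group $\Gamma$ acts on this moduli problem through its actions on $\p^2$ and on $E_\rho|_\ell$, so it acts on $N$. The fixed locus $N^\Gamma$ is smooth. Since there are no automorphisms, it parametrises framed $S$-equivariant bundles. Restriction to $\A^2\setminus o$ gives a morphism
\[ \varphi:N^\Gamma\to\Bun_G^\Gamma,\qquad \varphi(1)=E_\rho. \]

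\begin{lemm}\label{lem-smooth}
The morphism $\varphi$ is smooth at $1$.
\end{lemm}

\begin{proof}
The \v Cech map $\n\to H^1(\p^1,\bigoplus\g_k\otimes\oo(k))$ is an isomorphism. It is the differential of $N\to\Bun_G(\p^1)$, so it is $\Gamma$-equivariant. The differential of $\varphi$ is the induced isomorphism on invariants.
\end{proof}

\subsection{Uhlenbeck spaces}

For the rest of this section, $\g$ is a non zero semisimple Lie algebra and $G=\Aut(\g)\subset\GL(W)$, where $W=\g$.

We recall the ADHM construction from \cite[Chapters 2 and 3]{Na1} and \cite[\S3.1]{Na2}. Let $\mathcal U(n)$ be the affine quotient by $\GL_n$ of the variety of quadruples
\[ B_1,B_2\in\mathrm{End}(\C^n),\quad I:W\to\C^n,\quad J:\C^n\to W,\qquad [B_1,B_2]+IJ=0. \]
It contains as a dense open subset the moduli space $\mathcal U^\circ(n)$ of vector bundles $\mathcal E$ on $\p^2$ with $c_2=n$, together with an isomorphism $\mathcal E|_\ell\simeq W\otimes\oo_\ell$. The bundle attached to a quadruple is the cohomology of the monad
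\[ \oo(-1)^n\xrightarrow{\ \alpha\ }\oo^n\oplus\oo^n\oplus(W\otimes\oo)\xrightarrow{\ \beta\ }\oo(1)^n, \]
where $\alpha=(A_1,A_2,zJ)^t$ and $\beta=(-A_2,A_1,zI)$, with $A_1=zB_1-x$ and $A_2=zB_2-y$. The natural action of $\GL_2\times\GL(W)$ on $\mathcal U^\circ(n)$ extends to $\mathcal U(n)$.

The tangent space at $\mathcal E$ is $H^1(\mathcal{E}nd\,\mathcal E(-1))$. By Serre duality and the trace form, its dual is $H^1(\mathcal{E}nd\,\mathcal E(-2))$. Multiplication by $z$ is an isomorphism from the second space to the first. This is the Poisson structure attached by Bottacin \cite{Bot} to the bivector $\partial_x\wedge\partial_y$. It gives a symplectic form $\sigma$ on $\mathcal U^\circ(n)$, which is fixed by $\GL(W)$ and on which $\GL_2$ acts by $\det^{\pm1}$. The complement of $\mathcal U^\circ(n)$ has codimension at least $2\dim W-2\ge4$. By Flenner's extension theorem \cite{Fle}, the normalisation of $\mathcal U(n)$ is therefore a symplectic variety for $\sigma$.

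Let $\mathbf M$ be the moduli space of $G$-bundles on $\p^2$ trivialised along $\ell$. Such a bundle lifts uniquely, with its trivialisation, to the simply connected cover $\prod G_i$ of $G^\circ$, where the $G_i$ are almost simple. So $\mathbf M$ is a countable disjoint union of products $\prod\mathbf M_{G_i}^{d_i}$, where $d_i$ is the instanton number. We use the following results of Braverman, Finkelberg and Gaitsgory \cite[\S\S3--7]{BFG}; see also \cite[\S2]{Na2}.
\begin{itemize}
\item The variety $\mathbf M_{G_i}^d$ is smooth of dimension $2dh_i^\vee$, where $h_i^\vee\ge2$ is the dual Coxeter number.
\item It is open in the affine Uhlenbeck space $\mathcal U^d_{G_i}$, which is stratified by the varieties $\mathbf M_{G_i}^{d-b}\times\mathrm{Sym}^b\A^2$. In particular its complement has codimension at least $2$.
\item Passing to the adjoint bundle extends to a finite morphism from $\mathcal U^d_{G_i}$, with its reduced structure, to the ADHM space for the vector space $\mathrm{Lie}\,G_i$.
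\end{itemize}

The group $S$ acts on $\mathbf M$ and on $\mathcal U(n)$, through its action on $\p^2$ and through $\rho$ on the trivialisation.

\begin{lemm}\label{lem-uhl}
Let $M$ be an $S$-stable connected component of $\mathbf M$. There is an affine symplectic variety $X$ with an action of $S$ such that:

\emph{(i)} $M$ is an $S$-stable open subset of $X$, and $S$ acts on the symplectic form by a character of infinite order;

\emph{(ii)} the map $M\to\mathcal U^\circ(n)$, $E\mapsto\ad E$, is injective and extends to a finite morphism $X\to\mathcal U(n)$.
\end{lemm}

\begin{proof}
The $G$-structure on $\mathcal E=\ad E$ is determined by its Lie bracket. This is a section of a vector bundle which is trivial on a general line, so it is determined by its restriction to $\ell$. Hence $M\to\mathcal U^\circ(n)$ is injective.

Let $X$ be the normalisation of the closure of $M$ in $\prod\mathcal U^{d_i}_{G_i}$. Then $X\setminus M$ has codimension at least $2$. The direct sum of ADHM data defines a finite morphism, since it is homogeneous and only the vertex maps to the vertex. So we get a finite morphism $X\to\mathcal U(n)$. It is injective on $M$, so $X$ is the normalisation of its image. In particular the action of $S$ extends to $X$.

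The trace form of $\mathfrak{gl}(W)$ restricts to the Killing form of $\g$. Thus $\ad E$ is an orthogonal direct summand of $\mathcal{E}nd\,\mathcal E$, and $\sigma$ is non degenerate on the tangent space $H^1(\ad E(-1))$ of $M$. By the bound on the codimension, it defines a symplectic form on $X_\reg$. This form extends to a resolution by Lemma \ref{lem-ext}. Finally $t\in\Gm$ multiplies it by $t^{\pm2}$.
\end{proof}

\subsection{Slices as fixed loci}

For a point $E$ of $\Bun_G^\Gamma$, let $Z_E\subset N^\Gamma$ be its inverse image under $\varphi$. This is a locally closed subset.

\begin{prop}\label{prop-slice}
Let $Y$ be an irreducible component of $\overline{Z_E}$. There are $M\subset X$ as in Lemma \ref{lem-uhl}, a connected component $F$ of $M^S$, and a finite birational morphism from the closure of $F$ in $X$ onto $Y$.
\end{prop}

\begin{proof}
The points of $\mathbf M$ have no automorphisms. So $\mathbf M^S$ parametrises the $S$-equivariant bundles on $\p^2$ with an equivariant isomorphism to $E_\rho$ over $\ell$. Restriction to $\p^2\setminus o$ defines a morphism
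\[ \psi:\mathbf M^S\to N^\Gamma, \]
which is bijective by Lemma \ref{lem-points}.

The scheme $\mathbf M^S$ is smooth and has countably many connected components. On each of them, the conjugacy class of the action of $S$ on the fibre at $o$ is constant, by rigidity of homomorphisms from a linearly reductive group. By Lemma \ref{lem-points}, $Z_E$ is therefore a countable union of sets $\psi(F)$, where $F$ is a component of $\mathbf M^S$. Since $\C$ is uncountable, $Y=\overline{\psi(F)}$ for one of them. Let $M$ be the component of $\mathbf M$ containing $F$. It is $S$-stable. Let $F'$ be the closure of the image of $F$ in $\mathcal U(n)$. By Lemma \ref{lem-uhl}, the closure of $F$ in $X$ is finite and birational over $F'$. It remains to show that $\psi$ induces an isomorphism $F'\simeq Y$.

We compute $\psi$ at a point of $F$ with ADHM data $(B_1,B_2,I,J)$. The trace of a non empty word in $B_1,B_2$ is a function of non zero weight for $\Gm$, so it vanishes on $F'$. In particular $B_1$ and $B_2$ are nilpotent. Hence $A_1$ is invertible on $U_x$ and $A_2$ is invertible on $U_y$. For $w\in W$, the formulas
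\[ s_x(w)=(0,-zA_1^{-1}Iw,w),\qquad s_y(w)=(zA_2^{-1}Iw,0,w) \]
define trivialisations of $\ker\beta/\mathrm{im}\,\alpha$ over $U_x$ and $U_y$. They extend the given trivialisation on $\ell$. They are natural in the ADHM data and compatible with dilations, so they are $\Gm$-equivariant at a fixed point. Adding $\alpha(zA_2^{-1}A_1^{-1}Iw)$ to $s_x(w)$ kills its second component. So $s_x(w)=s_y(gw)$ in $\ker\beta/\mathrm{im}\,\alpha$, where, for $z=1$,
\[ g=1+JA_2^{-1}A_1^{-1}I=1+\sum_{a,b\ge0}JB_2^bB_1^aI\;x^{-a-1}y^{-b-1}. \]
This transition function has the normal form of Lemma \ref{lem-N} for the group $\GL(W)$. The normal form for $G$ is also one for $\GL(W)$, and normal forms are unique. So $g$ is the value of $\psi$.

By the first fundamental theorem for quivers \cite{LP}, the ring $\C[\mathcal U(n)]$ is generated by the traces of the words $\omega$ in $B_1,B_2$ and by the entries of the matrices $J\omega I$. The traces are constant on $F'$. By the relation $[B_1,B_2]=-IJ$, exchanging two adjacent letters of $\omega$ changes $J\omega I$ by a term $\pm(J\omega'I)(J\omega''I)$ with shorter words. By induction on the length, $\C[F']$ is generated by the entries of the matrices $JB_2^bB_1^aI$, that is, by the coefficients of $g$. So $g$ defines a closed embedding of $F'$, whose image is $\overline{\psi(F)}=Y$.
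\end{proof}

\section{Proof of Theorems \ref{thm-flags} and \ref{thm-bun}}\label{sec-proof}

In this section, stacks are smooth and locally of finite type, with affine diagonal. For a point $x$ of such a stack, let $T_x$ be the space of isomorphism classes of its first order deformations. The point $x$ defines a smooth locally closed substack of codimension $\dim T_x$. By Lemma \ref{lem-formal}, it makes sense to say that its closure satisfies (K).

\begin{lemm}\label{lem-stack}
Let $f:\mathcal X'\to\mathcal X$ be a morphism such that $T_x\to T_{f(x)}$ is bijective for every point $x$. Then each point of $\mathcal X'$ is open in the inverse image of its image. If all point closures in $\mathcal X$ satisfy \emph{(K)}, then so do those in $\mathcal X'$.
\end{lemm}

\begin{proof}
The morphism $f$ is smooth. So $f^{-1}(f(x))$ is smooth of codimension $\dim T_{f(x)}=\dim T_x$, and $x$ is open in it. Hence the closure of $x$ is an irreducible component of the inverse image of the closure of $f(x)$. Now apply Lemma \ref{lem-formal}.
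\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bun}]
By Proposition \ref{prop-K}, it is enough to show that all point closures in $\Bun_G^\Gamma$ satisfy (K).

Write $\g=\mathfrak z\oplus\g'$ with $\mathfrak z$ central and $\g'$ semisimple. The group $G$ acts on $\mathfrak z$ through a finite group. So for any $G$-bundle on $\p^1$, the associated bundle with fibre $\mathfrak z$ is trivial and has no $H^1$. Lemma \ref{lem-stack} therefore applies to the morphism induced by $G\to\Aut(\g')$. If $\g'=0$, every point is open and there is nothing to prove. So we may assume that $G=\Aut(\g)$ with $\g$ semisimple and non zero.

Let $E$ be a point, and let $E_\rho$ be a point of its closure (Lemma \ref{lem-points}). By Lemma \ref{lem-smooth}, $\varphi$ is a smooth chart near $1\in N^\Gamma$. In this chart the closure of $E$ is $\overline{Z_E}$. Let $Y$ be an irreducible component of $\overline{Z_E}$, and take $F\subset M\subset X$ as in Proposition \ref{prop-slice}. Then $F$ is open and dense in a component of $(X_\reg)^S$. By Lemma \ref{lem-uhl} and Proposition \ref{prop-fixed}, its closure satisfies (K). By Lemma \ref{lem-formal}, so does $Y$.
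\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flags}]
We may assume that $G$ is adjoint, so that the coweights $\chi_i=\chi_{P_i}$ are cocharacters. Put $h_i=h(P_i)$ and $X=G/P_1\times G/P_2\times G/P_3$. Since $h_i\ge2$ and $\sum1/h_i>1$, there is a finite subgroup $\Gamma\subset\SL_2$ such that the quotient map $q:\p^1\to\p^1/\Gamma\simeq\p^1$ has three branch points $b_1,b_2,b_3$, with ramification indices $h_1,h_2,h_3$.

Let $x=(g_iP_i)\in X$. Modify the trivial $G$-bundle on $\p^1$ at each point of $q^{-1}(b_i)$ by the point
\[ g_i\,\chi_i(t)^{-1}\,G[[t]] \]
of the affine Grassmannian, where $t$ is a local parameter. This point depends neither on $t$ nor on the representative $g_i$, because $\chi_i(t)P_i\chi_i(t)^{-1}\subset G[[t]]$. So the modification is invariant under $\Gamma$, and it defines a $\Gamma$-equivariant bundle $E_x$. The construction is algebraic in $x$ and $G$-equivariant. It gives a morphism
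\[ f:[X/G]\to\Bun_G^\Gamma. \]

We compute its differential. Let $\mathfrak p_i$ be the Lie algebra of $g_iP_ig_i^{-1}$. If $\g=\bigoplus\g_k$ is the grading defined by $g_i\chi_ig_i^{-1}$, then $\mathfrak p_i=\g_{\ge0}$, and $\g_k=0$ for $|k|\ge h_i$. At a point above $b_i$, the formal sections of $\ad E_x$ are $\bigoplus_kt^{-k}\g_k[[t]]$. Choose $t$ so that $t^{h_i}$ is a local parameter at $b_i$. A section is invariant under the stabiliser of the point exactly when it is a series in $t^{h_i}$. The term $t^{jh_i}\g_k$ is allowed when $jh_i\ge-k$. Since $|k|<h_i$, this means $j\ge0$ for $k\ge0$, and $j\ge1$ for $k<0$. Hence we have an exact sequence on $\p^1/\Gamma$:
\[ 0\to(q_*\ad E_x)^\Gamma\to\g\otimes\oo\to\bigoplus_{i=1}^3(\g/\mathfrak p_i)_{b_i}\to0. \]
As $H^1(\p^1,\oo)=0$, its connecting map induces an isomorphism
\[ \mathrm{coker}\Big(\g\to\bigoplus_i\g/\mathfrak p_i\Big)\simeq H^1(\p^1,\ad E_x)^\Gamma. \]
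The left side is the space of first order deformations of $x$ in $[X/G]$. The connecting map sends $(\xi_i)$ to the class defined by the principal parts $\xi_i$ at the points above $b_i$. Up to sign, this is the deformation of $E_x$ obtained by moving $g_iP_i$ in the direction $\xi_i$. So $f$ satisfies the hypothesis of Lemma \ref{lem-stack}.

We have shown that the point closures in $\Bun_G^\Gamma$ satisfy (K). Therefore the $G$-orbit closures in $X$ satisfy (K), and Proposition \ref{prop-K} gives (i) and (ii).

Finally, the inverse image in $X$ of a point of $\Bun_G^\Gamma$ is a subvariety in which all orbits are open, so it consists of finitely many orbits. By Lemma \ref{lem-points}, $X$ has countably many orbits. Since $\C$ is uncountable, every irreducible closed $G$-stable subset has a dense orbit. By noetherian induction there are finitely many orbits.
\end{proof}

\section{Examples}\label{sec-ex}

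\begin{exam}
For $\GL_n$, the triples $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$ give the series $E_6$, $E_7$ and $E_8$ of \cite{MWZ1}. For $\mathrm{Sp}_{2n}$ they give the corresponding series of \cite{MWZ2}. For both $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n}$, Theorem \ref{thm-flags} applies to triples formed by a maximal isotropic subspace, an isotropic subspace of any dimension, and a two step isotropic flag of any type.
\end{exam}

\begin{exam}
Let $G$ be of type $E_7$, and let $Q_1,\dots,Q_7$ be its maximal parabolic subgroups in Bourbaki's numbering. Their heights are $3,3,4,5,4,3,2$. So Theorem \ref{thm-flags} applies to $G/Q_7\times G/Q_6\times G/Q_i$ for every $i$. For $3\le i\le6$, no two of the factors form a spherical variety, by the classification in \cite{Ste}.
\end{exam}

\begin{exam}
Let $G=\mathrm{Sp}_6$, and let $P$ be the stabiliser of a Lagrangian subspace. The heights of $(P,P,B)$ are $(2,2,6)$. By \cite[Section 5]{AP}, some orbit closure in $G/P\times G/P\times G/B$ is not normal. So the normalisation is necessary in Theorems \ref{thm-flags} and \ref{thm-bun}. Condition (K) is unchanged by normalisation, and our method does not decide which closures are normal.
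\end{exam}

\begin{exam}
The inequality in Theorem \ref{thm-flags} cannot be weakened as a condition on the heights alone. Suppose that $\sum1/h_i\le1$. Let $n$ be a common multiple of the $h_i$, and let $P_i\subset\GL_n$ have $h_i$ blocks of equal size. The product of the three flag varieties has dimension
\[ \frac{n^2}2\Big(3-\sum_i\frac1{h_i}\Big)\ge n^2>\dim\mathrm{PGL}_n, \]
so it has infinitely many orbits. Some particular varieties violate the inequality and still have finitely many orbits, such as $\p^{n-1}\times G/B\times G/B$ for $G=\GL_n$ with $n\ge4$. Theorem \ref{thm-flags} does not cover them.
\end{exam}

\end{document}
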